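\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\mathrm d}
\newcommand{\w}{\mathrm w}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Scaling limit of critical fractional $\Phi^4$ dynamics\\ at the Wilson--Fisher fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}
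\maketitle

\begin{abstract}
We prove that the critical Langevin dynamics of the one-dimensional lattice $\Phi^4$ model with a fractional Laplacian of order $\sigma$ slightly above $1/2$ has a non-Gaussian scaling limit. The coupling constant is small but stays fixed as the size $N$ of the system grows, so the problem lies outside the weakly non-linear regime. The limit exists along the full sequence, is a reversible Markov process, and does not depend on the coupling. The time scale is $N^{z+o(1)}$, with a dynamic exponent $z$ that is also independent of the coupling. The proof combines the Polchinski equation for the invariant measure with a homogenization argument for Dirichlet forms that runs through all scales.

\smallskip\noindent{\it MSC classification: 60H17, 60K35, 82C27, 82C28}
\end{abstract}

\tableofcontents

\section{Introduction}

We study the behavior at large scales of the stochastic equation
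\begin{equation}\label{eq:sde}
 \dd\varphi_x=-\big((A\varphi)_x+\lambda\varphi_x^3+r\varphi_x\big)\,\dd t+\sqrt2\,\dd B_x,\qquad x\in\Z/N\Z,
\end{equation}
in the following setting.
\begin{itemize}
\item The $B_x$ are independent Brownian motions. The field $\varphi$ is identified with the periodic step function equal to $\varphi_x$ on $[x,x+1)$.
\item $A$ is a multiple of $(-\Delta)^{\sigma/2}$ compressed to step functions:
\[
 (A\varphi)_x=\sum_{y\in\Z\setminus\{x\}}J_{xy}(\varphi_x-\varphi_y),\qquad
 J_{xy}=c_J\int_x^{x+1}\!\!\int_y^{y+1}\frac{\dd x'\dd y'}{|x'-y'|^{1+\sigma}}.
\]
\item $\sigma=(1+\varepsilon)/2$, where $\varepsilon>0$ is small.
\item The coupling $\lambda>0$ and the mass $r\in\R$ do not depend on $N$.
\end{itemize}

\begin{dfn}
The dimension of the field is $\alpha:=(1-\sigma)/2$.
\end{dfn}

The rescaling $N^\alpha\varphi(N^\sigma t,Nx)$ preserves the linear part of \eqref{eq:sde} and multiplies $\lambda$ by $N^\varepsilon$. In weak universality, developed for equations with a fractional Laplacian by Duch \cite{Duch}, this growth is compensated by letting the non-linearity vanish as $N\to\infty$. The limit then solves a singular SPDE and is Gaussian at small scales.

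At fixed coupling a different limit is predicted. For a critical value of $r$ the dynamics should converge to a non-Gaussian process attached to the long-range Wilson--Fisher fixed point \cite{FMN}, on a time scale that dimensional analysis does not determine \cite{HHM}. We refer to \cite{Hairer} for the relation between such fixed points and singular SPDEs. Our result confirms that this limit exists. The precise version is Theorem~\ref{thm:main}.

\begin{thm}
Let $\varepsilon$ and then $\lambda$ be small. There are a critical mass $r$ and a time scale $\tau_N=N^{z+o(1)}$ such that the rescaled stationary solution $N^\alpha\varphi(\tau_Nt,Nx)$ converges to a non-Gaussian reversible Markov process. Neither this process nor $z$ depends on $\lambda$.
\end{thm}

\begin{rem}
To our knowledge, convergence of a stochastic dynamics at a Wilson--Fisher fixed point has not been proved before, even for a hierarchical model. Convergence of the invariant measures does not settle the question. The unit of time is renormalized at every scale, and one has to show that nothing else of the microscopic dynamics survives.
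\end{rem}

Sec.~\ref{sec:technique} outlines the argument, and Sec.~\ref{sec:result} states the result and reviews earlier work. Sec.~\ref{sec:decomp} decomposes the interaction into scales. Sec.~\ref{sec:static} constructs the critical mass and the limit of the invariant measure. Sec.~\ref{sec:aux} introduces auxiliary dynamics and proves estimates for them. Sec.~\ref{sec:homog} contains the homogenization theorem, which is the main step. Sec.~\ref{sec:conv} completes the proof.

\section{Technique of the proof}\label{sec:technique}

\subsection{A chain of dynamics}

We write the interaction as a superposition of squares of local averages, one for each interval of the line, and attach a Gaussian variable to each interval. These variables are grouped into dyadic levels, and the spins form level zero. The Polchinski equation shows that the law of the top $n$ levels converges as $N\to\infty$. It follows that the Langevin dynamics of this marginal law converges too.

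It remains to compare that dynamics with \eqref{eq:sde}. We remove one level at a time by increasing its speed $t$ to infinity. The derivative of the Dirichlet form in $\log t$ is the energy carried by the lowest remaining level. Theorem~\ref{thm:homog} says that, for functions which are slow on a scale $k$ levels higher, this energy is a fixed fraction of the total, up to an error $k^{-3}$. So removing a level only changes the unit of time, and the errors are summable. We never need to compute these changes of unit.

\subsection{Homogenization}

Theorem~\ref{thm:homog} is proved by induction on $k$. The gradient of a function, multiplied by the square root of the density, is a vector $\Psi$ in a Hilbert space with a tensor product structure. We study the expectations of bounded local operators in this vector.

Along the chain of dynamics, the induction hypothesis forces $\Psi$ to move almost orthogonally to the gradients of locally slow functions. Therefore $\Psi$ can be recovered from its successor by a local contraction. In this way an operator of arbitrarily long range is transported to a dynamics for which it spans a bounded number of levels. There slow functions are almost linear, and the expectation is independent of the function up to a small error $\eta$.

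The error $\eta$ is fixed. However, what remains after subtracting the constant is again a local operator, of norm $\eta$ and of longer range. Repeating the argument about $\log k$ times gives an error $\eta^{c\log k}\le k^{-4}$, which closes the induction.

\section{Statement of the result}\label{sec:result}

\subsection{Assumptions}

\begin{ass}
The process $\varphi$ is the stationary solution of \eqref{eq:sde}. The constant $c_J>0$ is fixed in Sec.~\ref{sec:decomp}; any other value reduces to this one by rescaling $\varphi$, $t$, $\lambda$ and $r$.
\end{ass}

\begin{dfn}
With $X:=N^{\alpha-1}\sum_x\varphi_x$ we set
\[
 \tau_N:=\int_0^\infty\E[X(t)X(0)]\,\dd t,\qquad
 \Phi_N(t,x):=N^\alpha\varphi(\tau_Nt,Nx),\quad x\in\mathbb T=\R/\Z.
\]
\end{dfn}

\subsection{Main theorem}

\begin{thm}\label{thm:main}
There are $\varepsilon_0,C>0$ with the following property. For every $\varepsilon\in(0,\varepsilon_0]$ there exist $\lambda_0>0$, an exponent $z\in[\sigma,\sigma+C\varepsilon]$ and a process $\Phi$ with values in $H^{-1}(\mathbb T)$ such that for every $\lambda\in(0,\lambda_0]$ and a suitable $r=r_c(\lambda)$:
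\begin{itemize}
\item[(A)] $(\Phi_N(t_1),\dots,\Phi_N(t_m))\to(\Phi(t_1),\dots,\Phi(t_m))$ in law as $N\to\infty$, for all $t_1,\dots,t_m$;
\item[(B)] $\tau_N=N^{z+o(1)}$, $\tau_{jN}/\tau_N\to j^z$ for every integer $j\ge1$, and the spectral gap of \eqref{eq:sde} is comparable to $1/\tau_N$ uniformly in $N$;
\item[(C)] $\Phi$ is a stationary reversible Markov process with a spectral gap, and for smooth $\psi$ we have $\E(\Phi(t)-\Phi(0),\psi)^2\le C_{\varepsilon,\psi}\,t^{1/2}$;
\item[(D)] $\Phi(0)$ is not Gaussian.
\end{itemize}
\end{thm}

\begin{proof}
The mass $r_c$ is constructed in Theorem~\ref{thm:static}. Part (D) follows from Lemma~\ref{lem:torus}. The other parts are deduced from Theorem~\ref{thm:homog} in Sec.~\ref{sec:conv}.
\end{proof}

\begin{rem}
At $r_c$ the model on $\Z$ has infinite susceptibility and a two-point function bounded by $C|x|^{-2\alpha}$. By (B), the same rescaling applied to $jN$ sites gives the limit $j^{-\alpha}\Phi(j^{-z}t,x/j)$, which is the form taken by scale invariance on a torus. By (C), the limit is neither frozen nor instantly decorrelated.
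\end{rem}

\begin{rem}
We do not prove the predicted strict inequality $z>\sigma$, and we do not construct the dynamics on the whole line. The proof uses reversibility. It also uses $\sigma<1$ when the line is cut into blocks, so dimensions two and three are not covered.
\end{rem}

\begin{rem}
The flow equation approach of \cite{Duch} has led to global results for fractional $\Phi^4$ equations \cite{DGR} and to a mass gap \cite{DG}. For recent progress on scaling-critical SPDEs at vanishing coupling, where the fluctuations are Gaussian, see \cite{GR,DS}.

For equilibrium models, non-Gaussian fixed points were constructed in \cite{BS} in the hierarchical case and in \cite{BMS,Abd} in the long-range case. Critical exponents of long-range lattice models in dimensions one to three were obtained in \cite{Slade}. Sec.~\ref{sec:static} belongs to this line of work. We give a proof because we need the estimates for one particular cutoff.

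On the dynamical side, the closest work we know is \cite{BB}, which determines the decay of the spectral gap in hierarchical models with Gaussian scaling limits.
\end{rem}

\begin{rem}
Several ideas are borrowed. Combining the flow equation \cite{Pol} with the inequality of Ding, Song and Sun \cite{DSS} is due to Bauerschmidt and Dagallier \cite{BD}. A flow in the range of the interaction is used for percolation by Hutchcroft \cite{Hut}. Lemma~\ref{lem:lsi} uses a version of the Brownian transport map \cite{MS}. Replacing a local perturbation of a Dirichlet form by a constant is the principle of the non-gradient method \cite{Var} and of quantitative homogenization \cite{AKM}. The transport by local contractions in Lemma~\ref{lem:transport} is modeled on quasi-adiabatic continuation \cite{HW}.
\end{rem}

\section{Scale decomposition}\label{sec:decomp}

Throughout $\varepsilon\le10^{-3}$. The constants $c,C$ and those implied by $\lesssim$ are absolute unless we say otherwise. In particular they do not depend on $\varepsilon$.

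\begin{dfn}
Fix an even $w\in C_c^\infty((-\frac12,\frac12))$ with $w\ge0$ and $\int w=1$. For an interval $e$ with center $y$ and length $|e|=\ell$ put
\[
 w_e(x):=\ell^{-1}w((x-y)/\ell),\qquad \dd e:=\sigma\ell^{-1-\sigma}\dd\ell\,\dd y,\qquad (W\varphi)(e):=(w_e,\varphi).
\]
We keep only intervals that contain an integer. On the torus, $y$ is taken modulo $N$.
\end{dfn}

For $x,x'$ in different unit cells we have $\int w_e(x)w_e(x')\,\dd e=c_J|x-x'|^{-1-\sigma}$, which fixes $c_J$. Hence $A=m-W^*W$ on step functions, where $m\lesssim1$ is the row sum of $W^*W$. Intervals of length at least $\ell\ge1$ contribute $\ell^{-\sigma}$ to this row sum.

Let $\varphi$ have the invariant law of \eqref{eq:sde} and put $Z:=W\varphi+\xi$, where $\xi$ is an independent white noise on $L^2(\dd e)$. With respect to the product of Lebesgue measure and white noise, $(\varphi,Z)$ has density proportional to
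\begin{equation}\label{eq:density}
 \exp\Big((Z,W\varphi)-\sum_x\big(\tfrac{m+r}2\varphi_x^2+\tfrac\lambda4\varphi_x^4\big)\Big).
\end{equation}
Conditioning on the restriction of $Z$ to a set $R$ of intervals removes the couplings $W^*1_RW$ from the law of $\varphi$ and adds the external field $W^*(1_RZ)$.

We use the following facts about ferromagnetic $\Phi^4$ measures, which follow from their Ising versions by \cite{SG}. Here $G$ is the two-point function at zero field.
\begin{itemize}
\item (Griffiths) $G$ increases with the couplings and decreases with $\lambda$, and $\E_0e^{(h,\varphi)}\le\E_0e^{(h',\varphi)}$ if $|h|\le h'$.
\item (FKG, GHS) The law increases stochastically with the field $h$. Covariances decrease with $h$ on $\{h\ge0\}$.
\item (Lebowitz) If the couplings increase at rate $\dot J$, then $\dot G\le G\dot JG$.
\item (Ding--Song--Sun \cite{DSS}, see also \cite{BD}) For every real field $h$ we have $0\le\Cov_h(\varphi_x,\varphi_y)\le G(x,y)$.
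\end{itemize}
Put $[u]:=(|u|,G|u|)^{1/2}$. Integrating the last inequality gives
\begin{equation}\label{eq:subg}
 |\E_h\varphi|\le G|h|,\qquad \E_he^{(u,\varphi-\E_h\varphi)}\le e^{[u]^2/2},\qquad \|p_h^{1/2}-p_{h'}^{1/2}\|_{L^2}\le[h-h'],
\end{equation}
where $p_h$ is the density in the field $h$.

\begin{dfn}
Let $G_\ell$ and $G^N_\ell$ be the zero-field two-point functions on $\Z$ (with free boundary conditions) and on $\Z/N\Z$ when only intervals shorter than $\ell$ are kept. Their row sums are $\chi_\ell$ and $\chi^N_\ell$. We say that $(\mathrm S_\delta)$ holds up to $\ell$ if $|r|\le\delta/2$ and $\chi_{\ell'}\le(1+\delta)\ell'^\sigma$ for $1\le\ell'\le\ell$.
\end{dfn}

\begin{lem}\label{lem:cov}
If $(\mathrm S_\delta)$ holds up to $\ell$ with $\delta$ small, then:
\begin{itemize}
\item[(A)] $\sum_xG_\ell(x)\cosh(c_0x/L)\le(1+\delta+(\ell/L)^2)\ell^\sigma$ for $L\ge\ell$, with $c_0>0$ absolute;
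\item[(B)] $G_\ell(x)\lesssim(1+|x|)^{-2\alpha}e^{-c|x|/\ell}$;
\item[(C)] for $\ell\le cN$, $G_\ell^N$ is at most the periodization of $G_\ell$ plus a kernel with row sums $O(\ell^{1+\sigma}/N)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Y_\ell(L)$ be the sum in (A). We claim that $Y_\ell(\ell)\le1.1\,\ell^\sigma$. For $\ell\le2$ this follows by comparison with $\lambda=0$. Assume it for $\ell/2$. Since $\cosh(ux)-1\le u^2(\cosh x-1)$ for $|u|\le1$, we get $Y_{\ell/2}(\ell)\le1.03(\ell/2)^\sigma$. The Lebowitz inequality then gives
\[
 \ell^\sigma/Y_\ell(\ell)\ge2^\sigma/1.03-(2^\sigma-1)\cosh(2c_0)\ge1/1.1.
\]
This proves the claim, and (A) follows from the same inequality for $\cosh$. By (A) and the Lebowitz inequality, $\partial_\ell G_\ell(x)\lesssim\ell^{\sigma-2}e^{-c_0|x|/\ell}$, which integrates to (B).

For (C), let $J'$ be the couplings from intervals containing a given integer. Without them the torus is a segment, so $G^N_\ell$ is at most the periodization of $G_\ell$ plus $G_\ell^NJ'G^N_\ell$. The average of $J'$ over that integer has row sums $O(\ell^{1-\sigma}/N)$. Thus $\chi^N_\ell\le\chi_\ell+C\ell^{1-\sigma}(\chi^N_\ell)^2/N$, and continuity in $\ell$ gives (C).
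\end{proof}

By (B), the indicator of $b$ consecutive sites has $[\,\cdot\,]^2\lesssim b^{1+\sigma}$. The same holds on the torus as long as $\chi^N_\ell\lesssim(\ell\wedge N)^\sigma$, because the Lebowitz inequality then gives $G^N_\ell\le G^N_b+Cb^{\sigma-1}$.

\section{Flow of the invariant measure}\label{sec:static}

\subsection{Flow equation and norms}

For $\ell=e^s$ let $\Lambda_s(h):=\log\E\exp\int h(x)\ell^\alpha\varphi(\ell x)\,\dd x$, computed in the model on $\Z$ with intervals shorter than $\ell$. Only the derivatives of $\Lambda_s$ are used. Identities for them are first written in finite volume, and the following decay allows passage to the limit.

Call $\psi$ a test function at $y$ if it is supported in $[y-1,y+1]$ and $\|\psi\|_{C^1}\le1$. Under $(\mathrm S_\delta)$, for $n\ge2$, test functions $\psi_i$ at $y_i$, and every $h$,
\begin{equation}\label{eq:cumulants}
 |D^n\Lambda_s(h)[\psi_1,\dots,\psi_n]|\le C_ne^{-c\diam(y_1,\dots,y_n)}.
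\end{equation}
For $n=2$ this is Lemma~\ref{lem:cov}(A) with the Ding--Song--Sun inequality. All higher derivatives are bounded by \eqref{eq:subg}. The general case follows by applying the Landau--Kolmogorov interpolation inequality to the second derivative in the two most distant directions.

Put $w_y:=w(\cdot-y)$. Apart from the term generating dilations, the flow equation is
\begin{equation}\label{eq:flow}
 \partial_s\Lambda=\frac\sigma2\int D^2\Lambda[w_y,w_y]\,\dd y+Q(\Lambda,\Lambda),\qquad
 Q(F,F'):=\frac\sigma2\int DF[w_y]\,DF'[w_y]\,\dd y.
\end{equation}
Let $\mathsf A$ be the continuum version of $A$, let $\mathsf J$ be the couplings from intervals longer than one, and set $\mathsf G:=(\mathsf A+\mathsf J)^{-1}$. This is the resolvent of a jump process with bounded jumps, so it is a probability kernel with exponential tails. The Gaussian fixed point is $\frac12(h,\mathsf Gh)$, and we write $v_s:=\Lambda_s-\frac12(h,\mathsf Gh)$.

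\begin{dfn}
Let $|h|_y:=\sup_x(1+|x-y|)^{-1}(|h(x)|+|h'(x)|)$. Let $\|F\|_{q,p,\kappa}$ be the least constant such that
\[
 |D^nF(h)[\psi_1,\dots,\psi_n]|\le\|F\|_{q,p,\kappa}\,(1+|h|_{y_1})^p\,e^{-\kappa\diam(y_1,\dots,y_n)},\qquad1\le n\le q.
\]
We set $\|F\|:=\|F\|_{6,p,\kappa}$ and $\|F\|_\w:=\|F\|_{5,2p,\kappa/2}$. Here $\kappa$ is a small absolute constant and $p\ge8$ is fixed in Lemma~\ref{lem:LY}. All functionals below are even and are finite sums of functionals invariant under a translation of length at most one.
\end{dfn}

By the Leibniz rule, $\|Q(F,F')\|_\w\lesssim\|F\|\|F'\|$.

The linearization of the flow at the Gaussian fixed point is
\[
 (S_tF)(h)=\E F(R_th+\zeta_t),\qquad R_th=L^{-\alpha}(k_t*h)(\cdot/L),\quad L=e^t.
\]
Here $k_t=L^{-\sigma}(1+J'\mathsf G)$, with $J'$ the couplings from lengths in $[1/L,1]$. It is a probability measure with exponential tails, uniformly in $t$. The field $\zeta_t$ is centered Gaussian, and $\zeta_t+R_t\zeta$ has the law of $\zeta$, an independent smooth Gaussian field with covariance $\mathsf J+\mathsf J^2\mathsf A^{-1}$.

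The functionals $P_n(h):=\frac1{n!}\int{:}(\mathsf Gh)^n{:}$, Wick ordered with respect to the covariance $\mathsf C=\mathsf A^{-1}-\mathsf G$ of $\mathsf G\zeta$, satisfy $S_tP_n=L^{1-n\alpha}P_n$. Define
\[
 \nu(F):=\operatorname*{mean}_y\E D^2F(\zeta)[w_y,1],\qquad g(F):=-\operatorname*{mean}_y\E D^4F(\zeta)[w_y,1,1,1],
\]
and $F^\perp:=F-\nu(F)P_2+g(F)P_4$. Then $\nu(S_tF)=e^{\sigma t}\nu(F)$ and $g(S_tF)=e^{\varepsilon t}g(F)$, and both functionals vanish on $F^\perp$. Wick's theorem gives
\[
 g(Q(P_4,P_4))=-\mathsf b,\qquad \mathsf b=3\sigma\int(\mathsf G*w*w*\mathsf G)\,\mathsf C\asymp1.
\]

\begin{lem}\label{lem:gauss}
If $\nu(F)=g(F)=0$, then $\|S_tF\|_\w\lesssim e^{-t/5}\|F\|_\w$.
\end{lem}

\begin{proof}
Let $\|F\|_\w=1$. Near $x$ the function $R_t\psi_i$ is $O(L^{-\alpha}e^{-c|x/L-y_i|})$, and its derivative is smaller by a factor $L$. Also $|R_th|_x\lesssim L^{-\alpha}|h|_{x/L}$. Inserting partitions of unity, we bound $D^nS_tF(h)$ by $CL^{1-n\alpha}(1+L^{-\alpha}|h|_{y_1})^{2p}$ times the required decay factor. As $1-5\alpha\le-1/5$, this suffices if $n=5$ or $|h|_{y_1}\ge L^\alpha$.

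Otherwise expand in $R_th$ up to four derivatives in total. The remainder is $O(L^{1-5\alpha})$ and odd orders vanish. We are left with terms
\[
 \E D^jF(\zeta_t)[R_tu_1,\dots,R_tu_j],\qquad j\in\{2,4\},
\]
where $u_1=\psi_1$ and each other $u_i$ is $h$ or a test function. The $R_tu_i$ vary on scale $L$. So up to $O(L^{-j\alpha})$ such a term equals $K_j(\prod_iR_tu_i)$, where $K_j(\psi):=\E D^jF(\zeta_t)[\psi,1,\dots,1]$.

The Fourier transform of $K_j$ is supported in $\{0\}\cup\{|k|\ge2\pi\}$. Convolving the argument with a Schwartz function of integral one and Fourier support in $(-2\pi,2\pi)$ replaces $K_j$ by its mean $\bar K_j$, at the same cost. Finally, expand $g(F)=0$ and $\nu(F)=0$ in the same way, writing $\zeta$ as $\zeta_t+R_t\zeta$. This gives first $\bar K_4=O(L^{-\alpha})$ and then $\bar K_2=O(L^{-3\alpha})$. Hence both terms are $O(L^{1-5\alpha})$.
\end{proof}

Let $\Lambda,\Lambda'$ be two solutions of the flow that satisfy $(\mathrm S_\delta)$ on the scales considered. They may have different parameters and be shifted in $s$. Put $F:=\Lambda-\Lambda'$.

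\begin{lem}\label{lem:LY}
There are absolute $p,t_0$ such that $\|F_{s+t}\|\lesssim\|F_s\|$ for $t\le t_0$ and
\[
 \|F_{s+t_0}\|\le\tfrac12\|F_s\|+C\|F_s\|_\w.
\]
\end{lem}

\begin{proof}
Use the units of scale $s$ and let $L=e^t$. The equation for $F$ is linear, so $F_{s+t}(h)=\E F_s(h_1)$. Here $h_\ell$ starts at $h_L=L^{-\alpha-\sigma}h(\cdot/L)$ and runs down to $\ell=1$, with noise of covariance $\dot J_\ell\,\dd\ell$ and drift $\frac12\dot J_\ell(\nabla\Lambda+\nabla\Lambda')$. The kernel $\dot J_\ell$ of couplings from length $\ell$ is positive, smooth on scale $\ell$, and has mass $\sigma\ell^{-1-\sigma}$.

The derivative of the drift is dominated by its value at zero field. By Lemma~\ref{lem:cov}(A), the linearized flow from $\ell$ to $1$ therefore has norm $O(\ell^{\sigma+\delta})$ in supremum norms with exponential weights on scale $L$. This has three consequences, where sizes are measured in $C^1$ near $x$.
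\begin{itemize}
\item The derivative of $h_1$ in the direction $\psi_i$ is $O(L^{-\alpha+\delta}e^{-c|x/L-y_i|})$.
\item By \eqref{eq:cumulants} and variation of constants, derivatives of order at most six are $O(L^Ce^{-c\max_i|x/L-y_i|})$.
\item The noise from lengths of order $\ell$ has size $\ell^{-\alpha-\sigma}$ and the drift vanishes at zero. Hence $\E(1+|h_1|_x)^q\le C_q(1+L^{-1/5}|h|_{x/L})^q$.
\end{itemize}
The chain rule now gives the first assertion. For the second, the term containing $D^6F_s$ contributes at most $C_pL^{1-6\alpha+6\delta}\|F_s\|$. The other terms contribute at most $C_pL^{C-p/5}\|F_s\|$ if $|h|_{y_1}\ge L$, and at most $C_{p,L}\|F_s\|_\w$ otherwise. The dilation by $L$ restores the decay rate $\kappa$. Choose $p$ and then $L$ large.
\end{proof}

Suppose that $\|v\|+\|v'\|\le\varrho$ on $[s_0,s]$, with $\varrho$ small. Abbreviate $\nu=\nu(F)$, $g=g(F)$, $\bar v=v+v'$, and put
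\[
 Y_s:=e^{-c(s-s_0)}\|F_{s_0}\|+\sup_{s_0\le u\le s}e^{-c(s-u)}(|\nu_u|+|g_u|),
\]
where $c$ is small. We have $F_s=S_{s-s_0}F_{s_0}+\int_{s_0}^sS_{s-u}Q(\bar v_u,F_u)\,\dd u$. Estimate $F^\perp$ by Lemma~\ref{lem:gauss}, insert the result in Lemma~\ref{lem:LY}, and absorb the term proportional to $\varrho$. We obtain
\begin{equation}\label{eq:ode}
\begin{gathered}
 \|F_s\|\lesssim Y_s,\qquad\|F_s^\perp\|_\w\lesssim e^{-c(s-s_0)}\|F_{s_0}\|+\varrho Y_s,\qquad\dot\nu=\sigma\nu+O(\varrho Y),\\
 \dot g=(\varepsilon-\mathsf b\,g(\bar v))\,g+O\big(\varrho(|\nu|+\|F^\perp\|_\w)+(|\nu(\bar v)|+\|\bar v^\perp\|_\w)Y\big).
\end{gathered}
\end{equation}
The last line uses that $g\circ Q$ involves only five derivatives of each argument.

\subsection{Critical trajectory}

\begin{thm}\label{thm:static}
For small $\varepsilon$ and $0<\lambda\le\lambda_0(\varepsilon)$ there is $r_c$ such that $(\mathrm S_\delta)$ holds at all scales with $\delta=C\varepsilon$. For large $s$,
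\begin{equation}\label{eq:fp}
 \|v_s+(\varepsilon/\mathsf b)P_4\|_\w\lesssim\varepsilon^{3/2}.
\end{equation}
As $s\to\infty$, $v_s$ converges in $\|\cdot\|$ to a limit independent of $\lambda$.
\end{thm}

\begin{proof}
\emph{Initial scales.} Let $\Lambda'$ correspond to $\lambda=r=0$. Its Hessian is the Galerkin approximation of $\mathsf G$ by step functions of mesh $e^{-s}$. These are dense in $H^{\sigma/2}$ as $s\to\infty$. Together with \eqref{eq:cumulants} this gives $\|v'_s\|\to0$. Fix $s_0$ such that $\|v'_s\|\le\varepsilon^2$ for $s\ge s_0$.

Let $r=\lambda\tilde r$ with $\tilde r$ bounded, and let $\lambda\to0$. Then $(\mathrm S_\varepsilon)$ holds up to $e^{s_0}$ by comparison with the Gaussian model. At scale $s_0$ the Hamiltonian is uniformly convex and of finite range. By the Helffer--Sj\"ostrand formula its cumulants decay exponentially in the rescaled diameter, at an absolute rate. So the second derivatives of $\Lambda_{s_0}$ in $(\lambda,r)$ are bounded in $\|\cdot\|$ by a constant depending on $s_0$. With $u=\nabla\Lambda'_{s_0}(h)$, first order perturbation theory gives
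\[
 F_{s_0}/\lambda\longrightarrow-\int\Big(\tfrac14e^{\varepsilon s_0}u^4+\tfrac12(e^{\sigma s_0}\tilde r+\mathrm{const})\,u^2\Big).
\]
Hence for small $\lambda$ there is an interval of masses on which $g_{s_0}\asymp\lambda e^{\varepsilon s_0}$ and $\|F_{s_0}\|\lesssim g_{s_0}$, and over which $\nu_{s_0}/g_{s_0}$ runs through $[-\sqrt\varepsilon,\sqrt\varepsilon]$.

\emph{Tuning of the mass.} Follow the flow while $|\nu|\le\sqrt\varepsilon g$. Suppose that up to $s$ we have $0<g\le2\varepsilon/\mathsf b$ and $|\dot g|\le cg/2$, and that $\varrho$ and $\delta$ are below small absolute constants. Then $Y\lesssim g$. Hence $\varrho\lesssim\varepsilon^2+\sup_{u\le s}g_u\lesssim\varepsilon$, and $(\mathrm S_{C\varepsilon})$ holds. For small $\lambda$ the terms in \eqref{eq:ode} that come from $F_{s_0}$ are negligible, and
\[
 \dot\nu=\sigma\nu+O(\varepsilon g),\qquad\dot g=\big(\varepsilon-\mathsf bg+O(\varepsilon^{3/2})\big)g.
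\]
These bounds improve all the suppositions. By the Lebowitz inequality and Lemma~\ref{lem:LY} the suppositions extend slightly beyond $s$, so they persist. The flow crosses $\nu=\pm\sqrt\varepsilon g$ transversally outwards. The masses leading to the two exits form disjoint non-empty open sets, so some mass $r_c$ leads to neither. For this mass, the equation for $g$ gives \eqref{eq:fp}.

\emph{Convergence.} Now let $F_s=\Lambda_s-\Lambda'_{s+t}$ for two critical trajectories, with $t\ge0$, and start \eqref{eq:ode} at a large scale. Let $\bar Y,\bar\nu,\bar g$ be the upper limits as $s\to\infty$ of the suprema over $t$ of $Y,|\nu|,|g|$. They are finite, and $\bar Y\le\bar\nu+\bar g$. Integrating the equation for $\nu$ from infinity gives $\bar\nu\lesssim\varepsilon\bar Y$. By \eqref{eq:fp}, $\dot g=-\varepsilon g+O(\varepsilon^{3/2}Y+\varepsilon|\nu|)+o(1)$, so $\bar g\lesssim\sqrt\varepsilon\,\bar Y$. Therefore $\bar Y=0$.
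\end{proof}

From now on $r=r_c$ and $\delta=C\varepsilon$.

\subsection{The torus}

Let $\ell=N/K$ and dilate the torus to length $K$. The restriction of $Z$ to intervals longer than $\ell$ then has a density $p_{N,K}\propto\exp\Lambda^N(h)$ with respect to a white noise that does not depend on $N$. Here $h=\int Z(e)w_e\,\dd e$, and $\Lambda^N$ is the torus version of $\Lambda_{\log\ell}$.

\begin{lem}\label{lem:torus}
We have $\chi^N_\infty\asymp N^\sigma$, with constants depending on $\varepsilon$. For each $K$ the densities $p_{N,K}$ converge in $L^1$ to a limit independent of $\lambda$. No limit point of $\Phi_N(0)$ is Gaussian.
\end{lem}

\begin{proof}
Let $K$ be large, $h$ periodic and $\psi$ a test function. Then
\begin{equation}\label{eq:local}
 |D\Lambda^N(h)[\psi]-D\Lambda_{\log\ell}(h)[\psi]|\lesssim e^{-cK}(1+\|h\|_\infty).
\end{equation}
To see this, condition both models on the intervals that cross the ends of an arc of half the length, centered at $\psi$. On the arc the two conditional laws differ only by a field supported within unit distance of the ends. By \eqref{eq:subg} its expected $L^1$ norm is $O(1+\|h\|_\infty)$. Lemma~\ref{lem:cov}(B) gives \eqref{eq:local}.

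By \eqref{eq:fp} and \eqref{eq:local}, for $K=K(\varepsilon)$ and large $N$, the magnetization in a constant field $u$ of order one is
\begin{equation}\label{eq:mag}
 M(u)=u-\frac\varepsilon{6\mathsf b}\big(u^3-3\mathsf C(0)u\big)+O(\varepsilon^{3/2}).
\end{equation}
Take $u^2=3\mathsf C(0)+6$. By GHS, $M'(u)\le M(u)/u\le1-c\varepsilon$. The Griffiths and GHS inequalities give
\[
 0\le\Lambda^N(h)\le\Lambda^N(u+|h|)\le C_K(1+\|h\|_{L^2})+\tfrac12(1-c\varepsilon)\|h\|_{L^2}^2.
\]
Under white noise, $h$ has a trace class covariance of norm one. So the normalization of $p_{N,K}$ and the moments of $\|h\|_{L^2}$ under $p_{N,K}$ are bounded. Since $\int h$ is the rescaled total spin plus independent noise, $\chi_\infty^N\lesssim N^\sigma$. The lower bound follows from $M'(0)\ge M(1)$.

For any large $K$, the variance bound at the end of Sec.~\ref{sec:decomp} now gives $\E\|h\|_{C^1}^2\le C_\varepsilon K$. Take two sizes $N,N'\to\infty$, with possibly different $\lambda$. By \eqref{eq:local} and Theorem~\ref{thm:static}, $|\Lambda^N-\Lambda^{N'}|\lesssim K^3e^{-cK}+o(1)$ on $\{\|h\|_{C^1}\le K\}$. Hence the total variation distance is at most $C_\varepsilon/K+o(1)$. The law for a given $K$ is a marginal of the law for any larger $K$, so convergence follows.

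The functions $\Lambda^N$ are convex and uniformly Lipschitz on bounded sets of $L^2$, so they converge pointwise on the support of $h$. If a limit point of $\Phi_N(0)$ were Gaussian, then so would be the limit of $Z$, and $\lim\Lambda^N$ would be quadratic on constant fields. This contradicts \eqref{eq:mag}.
\end{proof}

\section{Auxiliary dynamics}\label{sec:aux}

\begin{dfn}
Fix $\vartheta\in[1,2)$ and put $\ell_l:=\vartheta2^l$. All estimates are uniform in $\vartheta$. An \emph{index} is a site or an interval. Sites have level $0$, intervals shorter than $\ell_2$ have level $1$, and lengths in $[\ell_l,\ell_{l+1})$ have level $l\ge2$.

In the \emph{model} $(l,t)$, the variables of level at least $l$ are \emph{active} and the others are \emph{hidden}. The speed $\mathsf c$ equals $t$ on level $l$ and $1$ above. We allow $t>0$ if $l=0$ and $t\ge1$ otherwise, and put $T:=t\vee t^{-1}$. On functions of the active variables let
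\[
 \cE(f):=\E(\nabla f,\mathsf c\nabla f)=\langle f,\cL f\rangle,
\]
where $\nabla$ is the Malliavin derivative in the case of $Z$. The \emph{energy} of a set of indices is its contribution to $\cE(f)$. We write $1_l$ for the indicator of level $l$.
\end{dfn}

The density \eqref{eq:density} involves finitely many linear functionals of $Z$. Each model is therefore a finite-dimensional gradient diffusion times an Ornstein--Uhlenbeck process, and smooth cylinder functions form a core.

\begin{dfn}
A \emph{block} $I$ is an interval with integer ends. It has \emph{depth} $n$ if $|I|=2^{l+n}$. Its indices are its sites and the intervals contained in it. The \emph{system} $(I,h)$ is the measure \eqref{eq:density} on the variables of $I$, tilted by $e^{(h,\varphi)}$. The torus is also a system, of depth $n=\lfloor\log_2N\rfloor-l$. For the torus we always assume $n\ge n_0(\varepsilon)$.
\end{dfn}

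Given all other variables, those of a sub-block $I'$ form a system $(I',h')$. We call $h'$ the field of $I'$, and write $\E_{I'}$, $\Var_{I'}$ and $\cL_{I'}$ for the expectation, variance and generator of this system. The blocks of a partition are independent given the intervals that cross the cuts, so their generators commute. In every system, the covariance $K$ of $\varphi$ given the levels at least $l\ge1$ satisfies
\begin{equation}\label{eq:K}
 m_l\|K\|\le1+\delta,\qquad m_0=m_1:=m,\quad m_l:=\ell_l^{-\sigma}\ \ (l\ge2),
\end{equation}
with an extra term $O(2^{-n})$ on the torus. Note that $\|1_{\ge l}W\|^2\le m_l$.

\subsection{Functional inequalities}

\begin{lem}\label{lem:lsi}
In a system of depth $n$:
\begin{itemize}
\item[(A)] $\Var f+\Ent f^2\lesssim T2^{(\sigma+2\delta)n}\cE(f)$, with a constant depending on $\varepsilon$ for the torus.
\item[(B)] If $\bar f$ is the conditional expectation of $f$ given the levels at least $l'>l$, then
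\[
 \|f-\bar f\|^2\lesssim2^{l'-l}\|\nabla_{<l'}f\|^2,\qquad\|\nabla\bar f\|\le\|\nabla_{\ge l'}f\|+C\|f-\bar f\|.
\]
\item[(C)] If $l=0$ and $\tilde f=\E[f|\varphi]$, then $\|f-\tilde f\|\le\|\nabla_Zf\|$ and $\|\nabla\tilde f\|\le\|\nabla_\varphi f\|+C\|\nabla_Zf\|$.
\end{itemize}
\end{lem}

\begin{proof}
Reveal $Z$ in order of decreasing length. Then $Z=\hat\xi+WM_\ell(h_\ell)$ at length $\ell$, where $h_\ell$ is the field revealed so far, $M_\ell$ is the conditional mean of $\varphi$, and the innovation $\hat\xi$ is a white noise. The map $M_\ell$ is $\chi_\ell$-Lipschitz. By Gronwall's and the Cauchy--Schwarz inequalities, a unit change of $\hat\xi$ changes $h_\ell$ by at most $C\ell^{-\sigma/2}(|I|/\ell)^{\sigma/2+\delta}$. Lengths below one cost a bounded factor. Hence the active part of $Z$ is a Lipschitz image of $\hat\xi$, with squared constant $O(2^{(\sigma+2\delta)n})$. On the torus use Lemmas~\ref{lem:cov}(C) and \ref{lem:torus}. The Gaussian logarithmic Sobolev inequality gives (A) for $l\ge1$.

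Given $Z$ the spins are independent and uniformly log-concave. By \eqref{eq:subg} and the entropy inequality, $F=\E[f^2|Z]^{1/2}$ satisfies $|\nabla F|^2\lesssim\E[|\nabla_Zf|^2|Z]+\Ent(f^2|Z)$. This gives (A) for $l=0$.

The same proof for the conditional measure gives the first bound in (B). The second follows from $\nabla\bar f=\overline{\nabla_{\ge l'}f}+W\Cov(\varphi,f\,|\,Z_{\ge l'})$ and \eqref{eq:K}. Part (C) follows from $Z=W\varphi+\xi$.
\end{proof}

We write $\Av$ for averages over auxiliary random cuts. A \emph{grid} of depth $k$ is a partition into blocks of depth $k$ with a uniformly random offset.

\begin{lem}\label{lem:bochner}
Cut a system of depth at least $k$ into blocks $I'$ at random, so that an interval of length $D$ is cut with probability $O((D+1)2^{-l-k})$. Put $e_k:=T2^{-k/4}\cE(f)$. Then:
\begin{itemize}
\item[(A)] $\Av\sum_{I',I''}\langle\cL_{I'}f,\cL_{I''}f\rangle\lesssim\|\cL f\|^2+e_k$, and all terms are non-negative;
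\item[(B)] $\|\nabla_{\ge l+k}f\|^2\lesssim\|\cL f\|^2+e_k$;
\item[(C)] $\Av\sum_{I'}\big(\langle\cL f,\cL_{I'}f\rangle_-+\|\cL_{I'}f-\E[\cL_{I'}f|\mathrm{active}]\|^2\big)\lesssim e_k$.
\end{itemize}
\end{lem}

\begin{proof}
Put $v=\mathsf c\nabla f$. For a set $S$ of active indices let $\cL^S=\nabla^*1_S\mathsf c\nabla$, with the adjoint taken for the law of the active variables. Bochner's formula reads
\begin{equation}\label{eq:bochner}
 \langle\cL^Sf,\cL^{S'}f\rangle=\|(\mathsf c\otimes\mathsf c)^{1/2}\nabla_S\nabla_{S'}f\|^2+\E(1_Sv,H1_{S'}v).
\end{equation}
For $l\ge1$ we have $H=1-WKW^*$. For $l=0$, the diagonal of $H$ is $m+r+3\lambda\varphi_x^2$ on sites and $1$ on intervals, and the off-diagonal blocks are $-W$ and $-W^*$.

Divide the indices into those of each block and a remainder class. The off-diagonal kernel of $H$ is dominated by a deterministic one. Multiply that kernel by the probability that its two indices lie in different classes. With $b=2^{l+k}$ we have $\|(1\wedge\frac{|e|+1}b)W\|^2\lesssim b^{-\sigma}$. By Lemma~\ref{lem:cov}(A,C) the product has operator norm $O(2^{-\sigma k/2})$. Since $\|v\|^2\le T\cE(f)$, the Hessian terms between different classes total $O(e_k)$ on average. Summing \eqref{eq:bochner} proves (A) and the first part of (C) with $\cL^{I'}$ in place of $\cL_{I'}$.

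For (B) use the two classes $S=\{\text{level}\ge l+k\}$ and $S^c$, and note that $H\ge1/2$ on $S$ for large $k$.

Finally, $\cL^{I'}f=\E[\cL_{I'}f|\mathrm{active}]$. Up to sign, $\cL_{I'}f-\cL^{I'}f$ is the change in the conditional mean of $(W^*1_{I'}v,\varphi)$ when the hidden intervals crossing the cuts are revealed. Reveal them continuously. The conditional mean is a martingale, and all covariances along the way are at most the two-point function $G$ with cutoff $\ell_l$. So the variances sum to at most
\[
 \E\int_{e\text{ hidden, cut}}(w_e,GW^*|v|)^2\,\dd e.
\]
As $\sigma<1$, the average of this is $O(2^{-k}\|v\|^2)$.
\end{proof}

\subsection{Slow functions and local operators}

Fix $\gamma:=0.24$ and $\theta:=10^{-5}$. All depths below exceed a large absolute constant.

\begin{dfn}
Let $\mathcal H$ be the space of square integrable functions of all variables of a system, hidden ones included, with values in $L^2(\text{indices})$. The measure is the product of Lebesgue measure and white noise. If $p$ is the density of the system, put
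\[
 \Psi_f:=p^{1/2}\mathsf c^{1/2}\nabla f\in\mathcal H,\qquad\text{so that }\|\Psi_f\|^2=\cE(f).
\]
An \emph{operator on a block} $B$ is a bounded self-adjoint operator $O$ on the space $\mathcal H$ of $B$. In a larger system it acts on the components with index in $B$, treats the variables outside $B$ as parameters, and annihilates the other components. We write $\bar O$ for $|B|^{-1}$ times the sum of its translates that fit in the system. Thus $\|\bar O\|\le\|O\|$.
\end{dfn}

\begin{dfn}
Let $(I,h)$ have depth $n$. Its \emph{bulk} is the set of points at distance at least $2^{-\theta n}|I|$ from the ends. The field is \emph{$M$-bounded} if
\[
 |h_x|\le M|I|^{-\alpha-\sigma}(|I|/d_x)^{0.9},\qquad d_x:=1+\operatorname{dist}(x,\partial I).
\]
Let $U_{I,h}(\mu)$ consist of the $\Psi_f$ with $f$ in the spectral subspace $\{\cL\le\mu\}$. Compress to $U_{I,h}(2^{-n/5})$ the projection onto indices not contained in the bulk. Let $P_{I,h}$ be the spectral projection of this compression for $[0,2^{-\theta n/2}]$. If $h$ is not $2^{\gamma n}$-bounded, put $P_{I,h}:=0$ instead.
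\end{dfn}

\begin{dfn}
A function $f$ on a system $(I,h)$ of depth $n$ is \emph{regular} if
\begin{itemize}
\item $\cE(f)\le2$ and $\|\cL f\|^2\le2^{-n/10}$;
\item $h$ is $2^{(\gamma+\theta)n}$-bounded, and the indices within distance $2^{-2\theta n}|I|$ of the ends have energy at most $2^{-\theta n/4}$.
\end{itemize}
On the torus only the first condition is imposed.
\end{dfn}

Unit vectors in the range of $P_{I,h}$ come from regular functions. Apply Lemma~\ref{lem:bochner}(B) with $k/2$. If $T\le k^{20}$, it follows that for a grid of depth $k$
\begin{equation}\label{eq:bulk}
 \Av[\text{energy of indices not contained in the bulk of a cell}]\lesssim2^{-\theta k}\cE(f)+\|\cL f\|^2.
\end{equation}

\begin{lem}\label{lem:tail}
Let $(I,h)$ have depth $n$ and a $2^{(\gamma+\theta)n}$-bounded field. Let $I'\subset I$ have depth $n'$, where $n/n'\in[1.01,1.02]$, and lie at distance at least $2^{-3\theta n}|I|$ from the ends. Then the field of $I'$ is $\frac122^{\gamma n'}$-bounded, except with probability at most $\exp(-c2^{2\gamma n'})$. The same holds on the torus.
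\end{lem}

\begin{proof}
The field of $I'$ is $h+W^*1_R(W\varphi+\xi)$, where $R$ is the set of intervals not contained in $I'$. By \eqref{eq:subg} and Lemma~\ref{lem:cov}(B),
\[
 |\E\varphi_x|\lesssim2^{(\gamma+\theta)n}|I|^{-\alpha}(|I|/d_x)^{0.9}.
\]
At distance $d$ from the ends of $I'$ the mean field is therefore $O(2^{(\gamma+4\theta)n}|I|^{-\alpha}d^{-\sigma})$. This is much smaller than the allowed value, because $(\alpha-\gamma)(n-n')\ge8\theta n$.

Intervals of length about $\ell=2^j|I'|$ contribute a fluctuation that is smooth on scale $\ell$ and sub-Gaussian of size $\ell^{-\alpha-\sigma}$. For $j<0$ it is supported within $O(\ell)$ of the ends of $I'$. By Sobolev embedding, its supremum is at most $c2^{\gamma n'}2^{|j|/10}\ell^{-\alpha-\sigma}$ for all $j$, outside an event of the stated probability. Sum over $j$ and use $\alpha+\sigma+0.1<0.9$.

On the torus the mean vanishes, and the intervals longer than $N$ can be treated together. The $\varepsilon$-dependent constant of Lemma~\ref{lem:torus} enters the two-point function only through a term $C_\varepsilon N^{-2\alpha}$, which is harmless for $n\ge n_0(\varepsilon)$.
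\end{proof}

Take two independent grids, with cells $B$ of depth $4k$ and cells $I'$ of depth $k$. Consider the pairs such that $B$ lies in the system and $I'$ lies in the bulk of $B$. Let $h^B$ be the part of the field of $I'$ that comes from intervals contained in $B$. Define
\[
 P:=\sum P_{I',h^B},\qquad Q_k:=\Av P.
\]
Then $P$ is an orthogonal projection. Since $h^B$ depends only on the variables of $B$, we have $Q_k=\bar O$ for an operator $0\le O\le1$ on a block of depth $4k$. This operator depends on the model but not on the system.

Call a block of depth $j$ \emph{good} if its field is $\frac122^{\gamma j}$-bounded. Let $\Pi$ be the projection onto the indices of those $I'$ for which both $B$ and $I'$ are good. It commutes with $P$.

\begin{lem}\label{lem:restrict}
Let $n\ge8k$ and $T\le k^{20}$.
\begin{itemize}
\item[(A)] If $f$ is regular, then $\Av\|(1-\Pi)\Psi_f\|^2\lesssim2^{-ck}$.
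\item[(B)] For every $f$, $\Av\|(1-P)\Pi\Psi_f\|^2\lesssim2^{-ck}\big(\cE(f)+2^{k/4}\|\cL f\|^2\big)$.
\item[(C)] For every $f$, $\|P\Pi\Psi_f\|^2\lesssim\sum_{I'}\langle f,\cL_{I'}1\{\cL_{I'}\le2^{-k/10}\}f\rangle+2^{-k}\cE(f)$.
\end{itemize}
\end{lem}

\begin{proof}
(A) Descend from depth $n$ to depth $k$, or to $4k$, through depths with consecutive ratios in $[1.01,1.02]$. Use independent grids. Consider a step from $j$ to $j'$, and call the system itself, or a good cell of depth $j$, a parent. By \eqref{eq:bulk} and regularity, cut intervals and cells near the ends of parents carry energy $O(2^{-cj})$. The other cells $I'$ inside parents that fail to be good carry energy at most
\[
 \Big(\sum\E[1_{I'\text{ not good}}\Var_{I'}f]\Big)^{1/2}\Big(\sum\|\cL_{I'}f\|^2\Big)^{1/2}.
\]
In a parent $\hat I$, bound $\Var_{I'}f$ by $\E_{I'}g^2$ with $g=f-\E_{\hat I}f$. Then use the entropy inequality
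\[
 \E[1_Eg^2]\le(\Ent g^2+\E g^2)/\log(1/\mathbb P(E)).
\]
A parent has at most $2^{0.02j}$ cells. By Lemmas~\ref{lem:lsi}(A) and \ref{lem:tail}, the first sum is $O(T2^{(0.02+0.51-0.47)j})$. By Lemma~\ref{lem:bochner}(A), the second is $O(T2^{-0.098j})$ on average. Summing over the steps and using \eqref{eq:bulk} at depth $4k$ proves (A).

For (B) and (C) we compare, on a good pair, the true field $h'$ of $I'$ with $h^B$. Their difference is the field of $B$. Hence $h^B$ is $2^{\gamma k}$-bounded, and
\[
 |I'|^\sigma\|h'-h^B\|^2_{\ell^2(I')}\lesssim2^{8(\gamma+\theta)k-3(1+\sigma)k}\le2^{-2k}.
\]
Let $q_h$ be the density of the active variables in $(I',h)$, and define $D_h(q_h^{1/2}f):=q_h^{1/2}\mathsf c^{1/2}\nabla f$. By \eqref{eq:K}, $D_{h'}-D_{h^B}$ is a multiplication operator of norm $O(T2^{-k})$. By Lemma~\ref{lem:lsi}(A), the non-zero spectrum of $\left(\begin{smallmatrix}0&D_h^*\\D_h&0\end{smallmatrix}\right)$ is at distance at least $cT^{-1}2^{-0.26k}$ from zero.

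For self-adjoint operators $A_1,A_2$ and closed sets $S_1,S_2$ at distance $d$, one has $\|1_{S_1}(A_1)1_{S_2}(A_2)\|\lesssim\|A_1-A_2\|/d$, see \cite{BDM}. Moreover, by \eqref{eq:subg}, the square roots of the two conditional densities of the hidden variables differ by $O(2^{-k})$ in $L^2$, uniformly in the active ones. Consequently, for $\mu\ge2^{-k/2}$, each unit vector of $U(\mu)$ for one field is within $O(2^{-k/2})$ of $U(4\mu)$ for the other. This proves (C).

For (B), normalize the bracket on the right to one. By Lemma~\ref{lem:bochner}(A), the components of $\Psi_f$ orthogonal to the spaces $U_{I',h'}(2^{-k/5}/4)$ have total squared norm $O(T2^{-k/20})$ on average. So $\Pi\Psi_f$ is equally close to the sum of the spaces $U_{I',h^B}(2^{-k/5})$. By \eqref{eq:bulk} and Chebyshev's inequality, passing to the range of $P$ costs another $O(2^{-\theta k/2})$.
\end{proof}

\subsection{Operators of bounded depth}

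\begin{lem}\label{lem:base}
Let $T\le q^{20}$ and let $O$ be an operator on a block $B$, with $\|O\|\le1$ and $2^{l+q}\le|B|\le2^{l+q+1}$. There is a number $\beta$ such that every regular $f$ on a system $(I,h)$ of depth $n\ge C_1q$ satisfies
\[
 |\langle\Psi_f,(\bar O-\beta)\Psi_f\rangle|\lesssim2^{-cq}+2^{Cq}\delta^{1/2}.
\]
\end{lem}

\begin{proof}
\emph{The function is locally almost linear.} Extend $v=\mathsf c\nabla f$ by zero to all active indices of the line. Write $W_l=1_{\ge l}W$ and let $v_Z$ be the part of $v$ on intervals. Put $a=W_l^*v/m_l$ if $l\ge1$, and let $a$ be the part of $v$ on sites if $l=0$. Expanding the squares and using \eqref{eq:K}, or $|r|\le\delta$ when $l=0$, we find
\[
 |v_Z-W_la|^2+\big(a,(m_l-W_l^*W_l)a\big)\le(v,Hv)+\delta|v|^2.
\]
By \eqref{eq:bochner}, the expectation of the left side and $\|\nabla v\|^2$ are both $O(T^2(2^{-n/10}+\delta))$. The entries of $W_l^*W_l$ inside $B$ are at least $c|B|^{-1-\sigma}$. So the left side controls the distance of $1_Bv$ from $a_B\mathsf e$. Here $a_B$ is the mean of $a$ over $B$, and $\mathsf e$ is the indicator of the active indices of $B$.

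Take a grid of depth $j=\lfloor C_1q/20\rfloor$. For a translate $B$ inside a cell $I'$ put $\bar a_B:=\E_{I'}a_B$. The Poincar\'e inequality in $I'$ gives
\begin{equation}\label{eq:linear}
 |B|^{-1}\sum_B\|1_B\Psi_f-\bar a_B\,p^{1/2}\mathsf c^{-1/2}\mathsf e\|^2\lesssim2^j(2^{-2j}+\delta).
\end{equation}
By Lemma~\ref{lem:restrict}(A) and \eqref{eq:bulk}, we may keep only the translates in the bulk of good cells, at cost $O(2^{-cj})$.

Let $\beta(h)$ be the expectation of $O$ in the unit vector proportional to $p_{B,h}^{1/2}\mathsf c^{-1/2}\mathsf e$. In the second vector of \eqref{eq:linear} the expectation of $O$ equals $|\mathsf c^{-1/2}\mathsf e|^2\,\E[\bar a_B^2\,\E_{I'}\beta(h_B)]$, where $h_B$ is the field of $B$. Also $|B|^{-1}\sum_B\|1_B\Psi_f\|^2=\|\Psi_f\|^2+O(2^{-cq})$ by Lemma~\ref{lem:bochner}(B). It remains to show that $\E_{I'}\beta(h_B)$ is within $O(2^{-cj})$ of a fixed number.

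\emph{The distant field is forgotten.} Let $\hat B$ be the block of depth $j'=\lfloor0.99j\rfloor$ centered at $B$. By Lemma~\ref{lem:tail} we may assume that its field $\hat h$ is $2^{\gamma j'}$-bounded. Couple $(\hat B,\hat h)$ and $(\hat B,0)$ monotonically through $(\hat B,\hat h\vee0)$, with the same $\xi$. The two spin fields satisfy $\E|\varphi-\varphi'|\le2G|\hat h|$. Hence $\E|W(\varphi-\varphi')(e)|\lesssim2^{\gamma j'}|\hat B|^{-\alpha}$ for every $e\subset\hat B$ that meets $B$.

Intervals of length about $\ell$ that cross an end of $B$ have measure $O(\ell^{1-\sigma})$ and satisfy $[1_Bw_e]\lesssim\ell^{-1}(\ell\wedge|B|)^{\alpha+\sigma}$. Sum over dyadic $\ell$, add the direct contribution of $\hat h$, and use \eqref{eq:subg}:
\[
 \E|\beta(h_B)-\beta(h'_B)|\lesssim\E[h_B-h_B']\lesssim2^{\gamma j'}(|B|/|\hat B|)^\alpha.
\]
This is $O(2^{-cj})$ if $C_1$ is large, because $\gamma<\alpha$. So we can take for $\beta$ the mean of $\beta(h_B)$ in $(\hat B,0)$.
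\end{proof}

\section{Homogenization}\label{sec:homog}

\begin{dfn}
Property $(\mathrm H_k)$ holds if for every model with $T\le k^{10}$ there is a number $\beta_k$ such that $\|P_{I,h}(1_l-\beta_k)P_{I,h}\|\le k^{-3}$ for all systems $(I,h)$ of depth $k$.
\end{dfn}

\begin{thm}\label{thm:homog}
If $\varepsilon$ is small, then $(\mathrm H_k)$ holds for all $k\ge k_0$, where $k_0$ is absolute.
\end{thm}

Property $(\mathrm H_k)$ gives $\|P(1_l-\beta_k)P\|\le k^{-3}$. Let $f$ be regular on a system of depth at least $8k$. By Lemma~\ref{lem:restrict}(A,B), for every $g$,
\begin{equation}\label{eq:use}
\begin{gathered}
 \Av\|P(1_l-\beta_k)\Psi_f\|\lesssim k^{-3},\\
 |\langle\Psi_g,(1_l-\beta_k)\Psi_f\rangle|\lesssim k^{-3}\big(\cE(g)+2^{k/4}\|\cL g\|^2\big)^{1/2}.
\end{gathered}
\end{equation}

\subsection{Transport of local operators}

The next lemma removes the factor $2^{Cq}$ from Lemma~\ref{lem:base}. Put $C_2:=100/\theta$.

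\begin{lem}\label{lem:transport}
Let $\eta>0$ and let $q_0$ be large depending on $\eta$. There are $q_1$ and $\delta_1>0$ such that the following holds. Suppose that $\delta\le\delta_1$, $q\ge q_1$, and that $(\mathrm H_k)$ holds for $q_0/50\le k\le q$. Then for every model with $T\le q^{20}$ and every operator $O$ on a block of depth $q$ there is $\beta$ such that
\[
 \|P_{I,h}(\bar O-\beta)P_{I,h}\|\le\eta\|O\|\quad\text{for all }(I,h)\text{ of depth }n=C_2q.
\]
\end{lem}

\begin{proof}
Let $\|O\|=1$, let $l_0$ be the level of the given model, and let $\Psi_f$ be a unit vector in the range of $P_{I,h}$.

\emph{Step 1. The chain.} We pass from the given model to $(l_0+q-q_0,1)$. At level $l$ put $\rho:=l_0+q-l$. We increase $t$ to $\rho^8$ in $O(\rho^3\log\rho)$ \emph{small steps} $t\mapsto e^st$ with $s\le\rho^{-3}$, and then \emph{jump} to $(l+1,1)$. If initially $t>q^8$, we jump at once. If initially $t<q^{-8}$, which requires $l_0=0$, we first jump to $t=q^{-8}$.

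In each model let $u$ minimize
\[
 \mathcal J(u):=a\,\cE(u)+\omega\|u-f\|^2,\qquad\omega:=2^{-n/8},
\]
and put $\Psi:=a^{1/2}\Psi_u$. Initially $a=1$. A small step multiplies $a$ by $e^{-s\beta}$, where $\beta:=\langle\Psi,1_l\Psi\rangle/\|\Psi\|^2$. The exceptional first jump keeps $at$ fixed, and the other jumps keep $a$ fixed. So $a\le1$. Initially $\min\mathcal J\le1$ and $\|\Psi-\Psi_f\|\le2^{-n/5}/\omega$.

Primes will refer to the next model. We shall show that along the chain $\min\mathcal J$ increases and $\|\Psi\|$ decreases by at most $O(1/q_0)$ in total. Since $\|\Psi\|^2\le\min\mathcal J$, we may assume inductively that both are close to one. As a small step changes the form by a factor $1+O(s)$, this is then also true after the step.

\emph{Step 2. The function $a^{1/2}u$ is regular.} Let $\bar f$ be the conditional expectation of $f$ given the active variables. Lemma~\ref{lem:lsi}(B) gives $\mathcal J(\bar f)\le2^{2q}(a+\omega)$, so $a\ge2^{-3q}$. From $a\cL u=\omega(\bar f-u)$ we get $a\|\cL u\|^2\le2\omega/a\le2^{-n/10}$. The current depth is at least $n-q$, so the condition on $h$ holds.

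For the boundary condition, cut $I$ at random distances between $\frac122^{-\theta n}|I|$ and $2^{-\theta n}|I|$ from its ends. Let $I'$ be an end block and $\cE_{I'}$ its energy. Then
\[
 a\,\cE_{I'}(u)=a\langle f,\cL_{I'}u\rangle-a\langle f-\bar f,\cL_{I'}u\rangle-a^2\omega^{-1}\langle\cL u,\cL_{I'}u\rangle.
\]
By Lemma~\ref{lem:bochner}(C), the last two terms are on average at most $2^{-n/10}$. In the first term, replace $f$ by its conditional expectation given the active variables of $I'$ and everything outside $I'$. By Lemma~\ref{lem:lsi}(B) applied in $I'$, this function has energy at most $2^{2q}2^{-\theta n/2}$ in $I'$. The Cauchy--Schwarz inequality gives $\Av\,a\cE_{I'}(u)\lesssim2^{2q-\theta n/2}$. Long intervals are handled by Lemma~\ref{lem:bochner}(B). This proves regularity.

\emph{Step 3. Jumps.} At a jump to the next level, $\mathcal J'$ is the restriction of $\mathcal J$ to a subspace. Apply Lemma~\ref{lem:lsi}(B) to $u$. Since $t\ge\rho^8$ and $\omega\le a$, we get $\min\mathcal J'\le\min\mathcal J+O(\rho^{-4})$. As $\mathcal J$ is quadratic, $\|\Psi'-\Psi\|\lesssim\rho^{-2}$.

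At the exceptional jump $\mathcal J'\le\mathcal J$, with equality on functions of the spins. By Lemma~\ref{lem:lsi}(C), $\E[u'|\varphi]$ minimizes both functionals up to $O(q^{-4})$. The same conclusion follows.

\emph{Step 4. Small steps.} Put $k=\lfloor\rho/8\rfloor$. We claim that
\begin{equation}\label{eq:step}
 \|\Psi-Q_k\Psi'\|\lesssim s\rho^{-3}+2^{-c\rho}.
\end{equation}
With $b:=1_l-\beta$ we have $a'\mathsf c'=a\mathsf ce^{sb}$. Since $\langle\Psi,b\Psi\rangle=0$, we get $\min\mathcal J'\le\min\mathcal J+O(s^2)$. Put $y=a^{1/2}(u'-u)$. Subtracting the two Euler--Lagrange equations gives $\cE(y)\lesssim s^2$ and, for every $g$,
\begin{gather}
 \cE(g,y)+\tfrac\omega a\langle g,y\rangle=-s\langle\Psi_g,b\Psi\rangle+O(s^2\|\Psi_g\|),\label{eq:EL}\\
 \Psi'-\Psi=\Psi_y+\tfrac s2b\Psi+O(s^2).\label{eq:incr}
\end{gather}
Let $k'=\lfloor k/5\rfloor$. By \eqref{eq:use} with $g=a^{1/2}u$, both $\beta_k$ and $\beta_{k'}$ equal $\beta+O(\rho^{-3})$. In particular $\Av\|Pb\Psi\|\lesssim\rho^{-3}$.

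Split $y=y_1+y_2$, where $y_1$ is the spectral part with $\cL\le2^{-k'/4}$. Take $g=y_1$ in \eqref{eq:EL} and apply \eqref{eq:use} with $k'$. This gives $\cE(y_1)^{1/2}\lesssim s\rho^{-3}$. Also $\|y_2\|^2\lesssim2^{k/20}$.

For non-negative numbers $x_i$ and $\mu>0$,
\[
 \sum_ix_i1\{x_i\le\mu\}\le\min\Big(\sum_ix_i,2\mu\Big)+\mu^{-1}\sum_{i\ne j}x_ix_j.
\]
Apply this to the commuting operators $\cL_{I'}$ of a grid of depth $k$, with $\mu=2^{-k/10}$. By Lemma~\ref{lem:restrict}(C),
\[
 \|P\Pi\Psi_y\|^2\lesssim\cE(y_1)+\mu\|y_2\|^2+\mu^{-1}\sum_{I'\ne I''}\|(\mathsf c\otimes\mathsf c)^{1/2}\nabla_{I'}\nabla_{I''}y\|^2+2^{-k}.
\]
The last sum changes by a bounded factor if $\mathsf c$ is replaced by $\mathsf c'$. We can therefore estimate it by applying Lemma~\ref{lem:bochner}(A) to $u$ and to $u'$, each in its own model. Its average is $O(T2^{-k/4})$.

With \eqref{eq:incr} we obtain $\Av\|P\Pi(\Psi'-\Psi)\|\lesssim s\rho^{-3}+2^{-c\rho}$. By Step 2 and Lemma~\ref{lem:restrict}(A,B), the vectors $\Psi-P\Pi\Psi$ and $\Psi'-\Pi\Psi'$ are $O(2^{-c\rho})$ on average. Averaging over the grids gives \eqref{eq:step}.

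The errors of Steps 3 and 4 add up to $O(\rho^{-2})$ on each level, and hence to $O(1/q_0)$. Since $Q_k$ is a contraction, this verifies the assumption of Step 1.

\emph{Step 5. Conclusion.} At each small step replace $O$ by $O':=Q_kOQ_k$. Only the terms of $Q_k$ whose blocks meet the block of $O$ contribute. So $O'$ is an operator of norm at most one on a block longer by a factor $1+O(2^{-\rho/2})$. Translates for which the longer block does not fit in $I$ are negligible by Step 2. By \eqref{eq:step},
\[
 \langle\Psi,\bar O\Psi\rangle=\langle\Psi',\bar O'\Psi'\rangle+O(s\rho^{-3}+2^{-c\rho}).
\]
At jumps we leave $O$ unchanged. The final operator acts on a block of length between $2^{l_0+q}$ and $2^{l_0+q+1}$, which has depth about $q_0$ in the final model. It does not depend on $(I,h,f)$, because the $Q_k$ do not. Lemma~\ref{lem:base} provides a number $\beta$, independent of $(I,h,f)$, such that
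\[
 \langle\Psi_f,\bar O\Psi_f\rangle=\beta+O\big(1/q_0+2^{Cq_0}\delta^{1/2}\big)
\]
for the original $O$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:homog}}

Let $O$ be the projection onto the level $l$ indices of a block of depth $q$, and let $f$ be regular of depth at least $C_1q$. Then
\begin{equation}\label{eq:start}
 \langle\Psi_f,(1_l-\bar O)\Psi_f\rangle=O(2^{-cq}).
\end{equation}
With $q=\lfloor k/C_1\rfloor$, Lemma~\ref{lem:base} bounds the norm in $(\mathrm H_k)$ by $C(2^{-ck}+2^{Ck}\delta^{1/2})$. So there is an absolute $k_0$ such that, for any $k_1$, property $(\mathrm H_k)$ holds on $[k_0,k_1]$ once $\delta$ is small.

Set $\eta=(4C_2)^{-12}$. Choose $q_0\ge50k_0$ and $q_1$ as in Lemma~\ref{lem:transport}, then a large $k_1\ge q_1^2$, and finally $\varepsilon$.

Let $k>k_1$ and assume the property on $[k_0,k-1]$. Fix a model with $T\le k^{10}$, and let $\Psi$ be a unit vector in the range of $P_{I,h}$ for a system of depth $k$. Start from the operator $O$ in \eqref{eq:start} with $q=\lceil\sqrt k\rceil$.

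Suppose that $O$ acts on a block of depth $q\ge\sqrt k$ and that $8C_2q\le k$. Let $\beta$ be given by Lemma~\ref{lem:transport}. Apply Lemma~\ref{lem:restrict}(A,B) with cells $I'$ of depth $C_2q$. A given translate of $O$ is cut by the grid with probability at most $2^{-q}$. Therefore
\[
 \langle\Psi,(\bar O-\beta)\Psi\rangle=\Av\sum_{I'}\big\langle\Psi,P_{I',h^B}(\bar O_{I'}-\beta)P_{I',h^B}\Psi\big\rangle+O(2^{-cq}),
\]
where $\bar O_{I'}$ is formed inside $I'$. The main term equals $\langle\Psi,\bar O_1\Psi\rangle$, where
\[
 O_1:=|I'|^{-1}\sum_{I'\subset\text{bulk of }B}P_{I',h^B}(\bar O_{I'}-\beta)P_{I',h^B}
\]
and the sum runs over all translates. This is an operator on a block $B$ of depth $4C_2q$. It is independent of $(I,h,\Psi)$, and $\|O_1\|\le\eta\|O\|$.

We can repeat this at least $\log k/(3\log(4C_2))$ times, and the last operator has norm at most $k^{-4}$. If $\beta_k$ is the sum of the constants subtracted, then
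\[
 |\langle\Psi,(1_l-\beta_k)\Psi\rangle|\le k^{-4}+C2^{-c\sqrt k}\le k^{-3}.
\]
This is $(\mathrm H_k)$. \qed

\section{Convergence of the dynamics}\label{sec:conv}

We now work on the torus, and constants may depend on $\varepsilon$. The Green operator of a model acts on square integrable functions $F$ of $(\varphi,Z)$ and is defined by
\[
 \langle F,\cG F\rangle=\sup_u\big(2\Cov(F,u)-\cE(u)\big).
\]
Put $\tau:=\langle X,\cG X\rangle$ and $\Theta:=\cG/\tau$. We write $\tau^{(l)},\Theta^{(l)}$ for the model $(l,1)$. For \eqref{eq:sde} the form is $\|\nabla_\varphi u\|^2$ on functions of the spins, and the same definitions give $\cG_N$, $\tau_N$ and $\Theta_N$.

For smooth $\psi$ let $\psi_N=N^{\alpha-1}\psi(\cdot/N)$ and $X_\psi=(\psi_N,\varphi)$, so that $X=X_1$. For $l\ge2$ let $X_\psi^{(l)}=m_l^{-1}(Z,1_{\ge l}W\psi_N)$. By Lemma~\ref{lem:torus}, $\|X_\psi\|\lesssim\|\psi\|_{L^2}$ and $\|X\|\asymp1$. The kernel $m_l^{-1}W^*1_{\ge l}W$ is an approximate identity on scale $\ell_l$. Hence at depth $n$
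\begin{equation}\label{eq:test}
 \|\nabla X_\psi^{(l)}\|^2+\|X_\psi-X^{(l)}_\psi\|^2\le C_\psi2^{-\sigma n}.
\end{equation}
Testing with $X^{(l+2)}_1$ shows that $\tau\gtrsim2^{\sigma n}$ in every model $(l,t)$. Together with Lemma~\ref{lem:lsi}(A),
\begin{equation}\label{eq:tau}
 2^{\sigma n}\lesssim\tau^{(l)}\lesssim\|\cG^{(l)}\|\lesssim2^{(\sigma+2\delta)n}.
\end{equation}

\begin{lem}\label{lem:compare}
If $l\ge2$ and the depth $n$ is large, then
\[
 |\langle F,(\Theta_N-\Theta^{(l)})F\rangle|\lesssim n^{-1}\langle F,\Theta^{(l)}F\rangle+2^{-n/3}\|F\|^2.
\]
If $N$ is increased with $\ell_l$ fixed, then $\tau_N/\tau^{(l)}$ changes by a factor $1+O(1/n)$.
\end{lem}

\begin{proof}
Consider a level $l'<l$, of depth $j>n$. Let $t$ run from $1$ to $j^8$, or from $j^{-8}$ to $j^8$ if $l'=0$. The function $u=\cG F$ is regular after division by $(\cE(u)+2^{j/10}\|F\|^2)^{1/2}$. Theorem~\ref{thm:homog} and \eqref{eq:use}, with $k=\lfloor j/8\rfloor$, give
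\[
 t\partial_t\langle F,\cG F\rangle=-\langle\Psi_u,1_{l'}\Psi_u\rangle
 =-\beta_k\langle F,\cG F\rangle+O(j^{-3})\big(\langle F,\cG F\rangle+2^{j/10}\|F\|^2\big).
\]
In particular $t\partial_t\log\tau=-\beta_k+O(j^{-3})$. So $\beta_k$ cancels in the derivative of $\Theta$. It also cancels in the ratio of the values of $\tau$ on two tori, if we use the same $k$ and the same range of $t$ on both.

At $t=j^8$ put $\cG'=\cG^{(l'+1)}$, and at $t=j^{-8}$ put $\cG'=t^{-1}\cG_N$. By Lemma~\ref{lem:lsi}(B,C),
\[
 \langle F,\cG'F\rangle^{1/2}\le\langle F,\cG F\rangle^{1/2}\le(1+Cj^{-4})\langle F,\cG'F\rangle^{1/2}+C\|F\|.
\]
Since $\tau\gtrsim2^{j/2}$, the whole level changes $\langle F,\Theta F\rangle$ by a factor $1+O(j^{-2})$ and an additive term $O(2^{-j/3}\|F\|^2)$. It changes the ratio for two tori by a factor $1+O(j^{-2})$. Now combine the levels $j>n$.
\end{proof}

Taking $n$ fixed gives $\|\Theta_N\|\lesssim1$. Applying the lemma again, we get
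\begin{equation}\label{eq:norm}
 \|\Theta_N-\Theta^{(l)}\|\lesssim1/n\quad\text{uniformly in }N.
\end{equation}

\begin{lem}\label{lem:top}
Fix a large $K$ and choose $\vartheta,l$ with $\ell_l=N/K$. As $N\to\infty$, the number $\tau^{(l)}$ converges, and so do the multi-time correlations of bounded functions in the model $(l,1)$. The limits do not depend on $\lambda$.
\end{lem}

\begin{proof}
After dilation the model is the form $\int|\nabla u|^2p_{N,K}$ on a fixed white noise space. Let $p,p'$ be the densities for two large sizes, with possibly different $\lambda$. Let $R,R'$ be the resolvents $(1+\cL)^{-1}$. By Lemma~\ref{lem:torus}, $D:=\log(p/p')\to0$ in probability. Moreover $|\nabla D|\lesssim\|h\|_{L^2}$, which has bounded moments.

For $|F|\le1$ we have $\langle F,(1-R)F\rangle=\min_u(\cE(u)+\|u-F\|^2)$, and the minimizer is bounded by one. Multiply it by a Lipschitz function of $D$ that equals one for $|D|\le\eta$ and zero for $|D|\ge2\eta$. This gives a competitor for $p'$ whose cost is at most $e^{2\eta}$ times the minimum for $p$, plus $o(1)$. By symmetry and polarization, $RF-R'F\to0$ in $L^1$, hence in $L^2$, uniformly in $|F|\le1$.

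The same follows for polynomials in the resolvent. By uniform approximation it follows for the semigroup and, in view of the gap \eqref{eq:tau}, for $\cG$. Finally, by \eqref{eq:test} and \eqref{eq:subg}, $X$ is approximated in $L^2$, uniformly in $N$, by bounded functions of boundedly many top levels. Their conditional expectations converge by Lemma~\ref{lem:torus}. So $\tau^{(l)}$ converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(A) For $t>0$ the semigroup of $\Phi_N$ is $F\mapsto\E F+\exp(-t/\Theta_N)F$, where $x\mapsto e^{-t/x}$ is extended continuously by zero at $x=0$. By \eqref{eq:norm}, it is approximated in operator norm, uniformly in $N$, by the semigroup of the model $(l,1)$ at time $t\tau^{(l)}$ as $K=N/\ell_l\to\infty$. By \eqref{eq:test}, a bounded Lipschitz function of finitely many $X_\psi$ is approximated by the same function of the $X^{(l)}_\psi$. Lemma~\ref{lem:top} now shows that all multi-time correlations of such functions converge, with limits independent of $\lambda$. Tightness in $H^{-1}$ follows from $\|X_\psi\|\lesssim\|\psi\|_{L^2}$.

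(B) The inverse gap is $\tau_N\|\Theta_N\|\asymp\tau_N$. By Lemmas~\ref{lem:compare} and \ref{lem:top}, $\tau_{jN}/\tau_N$ converges to some $\kappa_j$. By Lemma~\ref{lem:compare} at fixed depth and \eqref{eq:tau},
\[
 (N'/N)^\sigma\lesssim\tau_{N'}/\tau_N\lesssim(N'/N)^{\sigma+2\delta}\qquad(N'\ge N).
\]
Hence $\log\tau_N/\log N\to z:=\log_2\kappa_2\in[\sigma,\sigma+2\delta]$, and $\kappa_j=j^z$.

(C) Stationarity, reversibility and exponential decay of correlations pass to the limit. For the Markov property let $F$ be a bounded Lipschitz cylinder function. By (A) and the proof of Lemma~\ref{lem:top}, $\E[F(\Phi_N(t))|\Phi_N(0)]$ is approximated in $L^2$, to any accuracy and for all large $N$, by a fixed bounded Lipschitz cylinder function of the rescaled $Z$. Averaging over $\xi$ turns this into a fixed bounded continuous function of $\Phi_N(0)$. So in the limit, the conditional expectation of $F(\Phi(t))$ given the past is a function of $\Phi(0)$.

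For continuity in time let $F=1\{\Theta_N\le x\}X_\psi$, so that $\Cov(F,X_\psi)=\|F\|^2$. Testing with $X_\psi^{(l)}$ and using \eqref{eq:test} and \eqref{eq:tau}, we get
\[
 \langle F,\Theta^{(l)}F\rangle\ge c_\psi2^{-2\delta n}\big(\|F\|^2-C_\psi2^{-n/4}\|F\|\big)_+^2.
\]
By Lemma~\ref{lem:compare} the left side is $O(x+2^{-n/3})\|F\|^2$. Choose $2^{-n/3}\asymp x$. Then $\limsup_N\|F\|^2\le C_\psi x^{1/2}$. Integrating $1-e^{-t/x}$ against the spectral measure of $X_\psi$ gives the stated bound.

(D) This was shown in Lemma~\ref{lem:torus}.
\end{proof}

\section*{List of symbols}

\begin{center}
\begin{tabular}{llc}\hline
Symbol & Meaning & Section\\\hline
$\alpha$ & Dimension of the field, $(1-\sigma)/2$ & 1\\
$W$, $Z$ & Local averages and their noisy observations & 4\\
$G_\ell$, $\chi_\ell$ & Two-point function and susceptibility with cutoff $\ell$ & 4\\
$\delta$ & Bound on the relative excess of $\chi_\ell$ over $\ell^\sigma$ & 4\\
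$\Lambda_s$, $\nu$, $g$ & Generating functional, effective mass and coupling & 5\\
$(l,t)$, $T$ & Auxiliary model and $t\vee t^{-1}$ & 6\\
$\Psi_f$, $\bar O$ & Gradient vector and translation average of an operator & 6\\
$P_{I,h}$, $Q_k$ & Projection onto slow gradients and its local average & 6\\
$\cG$, $\Theta$ & Green operator and its normalization & 8\\\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\bibitem{Abd} A.~Abdesselam, A complete renormalization group trajectory between two fixed points, Comm. Math. Phys. 276 (2007).
\bibitem{AKM} S.~Armstrong, T.~Kuusi, J.-C.~Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.
\bibitem{BB} R.~Bauerschmidt, T.~Bodineau, Spectral gap critical exponent for Glauber dynamics of hierarchical spin models, arXiv:1809.02075.
\bibitem{BD} R.~Bauerschmidt, B.~Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, Comm. Pure Appl. Math. 77 (2024).
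\bibitem{BDM} R.~Bhatia, C.~Davis, A.~McIntosh, Perturbation of spectral subspaces and solution of linear operator equations, Linear Algebra Appl. 52/53 (1983).
\bibitem{BS} P.~Bleher, Ya.~Sinai, Critical indices for Dyson's asymptotically-hierarchical models, Comm. Math. Phys. 45 (1975).
\bibitem{BMS} D.~Brydges, P.~Mitter, B.~Scoppola, Critical $(\Phi^4)_{3,\epsilon}$, Comm. Math. Phys. 240 (2003).
\bibitem{DS} Y.~Deng, H.~Shen, The four-dimensional Anderson model: a case study for critical SPDEs, arXiv:2607.10105.
\bibitem{DSS} J.~Ding, J.~Song, R.~Sun, A new correlation inequality for Ising models with external fields, Probab. Theory Related Fields 186 (2023).
\bibitem{Duch} P.~Duch, Flow equation approach to singular stochastic PDEs, arXiv:2109.11380.
\bibitem{DG} P.~Duch, M.~Gubinelli, Mass gap for the fractional $\Phi^4_2$ model, arXiv:2611.17119.
\bibitem{DGR} P.~Duch, M.~Gubinelli, P.~Rinaldi, Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime, arXiv:2303.18112.
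\bibitem{FMN} M.~Fisher, S.~Ma, B.~Nickel, Critical exponents for long-range interactions, Phys. Rev. Lett. 29 (1972).
\bibitem{GR} S.~Gabriel, T.~Rosati, Fluctuations in the weakly coupled 4D Anderson Hamiltonian, arXiv:2602.22509.
\bibitem{Hairer} M.~Hairer, Renormalisation of parabolic stochastic PDEs, Jpn. J. Math. 13 (2018).
\bibitem{HHM} B.~Halperin, P.~Hohenberg, S.~Ma, Calculation of dynamic critical properties using Wilson's expansion methods, Phys. Rev. Lett. 29 (1972).
\bibitem{HW} M.~Hastings, X.-G.~Wen, Quasiadiabatic continuation of quantum states, Phys. Rev. B 72 (2005).
\bibitem{Hut} T.~Hutchcroft, Critical long-range percolation I: High effective dimension, preprint, 2025.
\bibitem{MS} D.~Mikulincer, Y.~Shenfeld, The Brownian transport map, Probab. Theory Related Fields 190 (2024).
\bibitem{Pol} J.~Polchinski, Renormalization and effective Lagrangians, Nuclear Phys. B 231 (1984).
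\bibitem{SG} B.~Simon, R.~Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, Comm. Math. Phys. 33 (1973).
\bibitem{Slade} G.~Slade, Critical exponents for long-range $O(n)$ models below the upper critical dimension, Comm. Math. Phys. 358 (2018).
\bibitem{Var} S.~R.~S.~Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, Pitman Res. Notes Math. Ser. 283 (1993).
\end{thebibliography}

\end{document}
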